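# On the automorphisms of finite covers of $\overline M_{g,n}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\overline M_\Gamma$ be the Deligne–Mumford compactification of the quotient of Teichmüller space by a finite index subgroup $\Gamma$ of the mapping class group. We prove that, outside an explicit finite list of pairs $(g,n)$, every isomorphism between two such varieties is induced by a mapping class. In particular $\operatorname{Aut}(\overline M_\Gamma)\cong N(\Gamma)/\Gamma$. In genus zero this holds for all $n\geq7$, and we show that it fails for $n=5,6$. As applications we compute the automorphism groups of the spaces of admissible covers with at least eight simple branch points, and of the moduli spaces of stable Prym and spin curves of genus $g\geq5$.

**Contents**

1. Finite covers of $\overline M_{g,n}$ and their strata
2. Morphisms from products
3. Curves in the boundary
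4. On the automorphisms of $\overline M_\Gamma$

## Introduction

Many classical moduli spaces parametrize curves with a finite amount of additional data, such as a level structure, a theta characteristic or a branched cover. Let $T_{g,n}$ be Teichmüller space, of dimension $N=3g-3+n$, and let $\mathrm{Mod}_{g,n}$ be the mapping class group, where the marked points may be permuted. The components of these moduli spaces have the form $M_\Gamma=T_{g,n}/\Gamma$ with $\Gamma\subseteq\mathrm{Mod}_{g,n}$ of finite index. They are compactified by the normalization $\overline M_\Gamma$ of $\overline M_{g,n}/S_n$ in $M_\Gamma$. The case $g=0$ includes the components of the normalized spaces of admissible covers of $\mathbb P^1$ [HM].

The automorphisms of the open variety $M_\Gamma$ are governed by the theorem of H. L. Royden [Ro] and of C. Earle and I. Kra [EK]. For $\overline M_\Gamma$ one must first decide whether an automorphism preserves the boundary. A. Gibney, S. Keel and I. Morrison proved this for $\overline M_g$ [GKM]. The groups $\operatorname{Aut}(\overline M_{0,n})$ and $\operatorname{Aut}(\overline M_{g,n})$ were computed by A. Bruno and M. Mella [BM] and by A. Massarenti [Ma]. These works rest on a classification of the fibrations and contractions of $\overline M_{g,n}$. No such classification is available for an arbitrary cover, whose Picard group is not even known.

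We solve the problem for all $\Gamma$ at once. Call $(g,n)$ *large* in the following cases:
$$g=0,\ n\geq7;\qquad g=1,\ n\geq10;\qquad g=2,\ n\geq5;\qquad g\in\{3,4\},\ n\geq1;\qquad g\geq5.$$
Every pair with $N\geq10$ is large. Our main result is the following.

**Theorem 1.** *Let $(g,n)$ and $(g',n')$ be large, and let $\Gamma\subseteq\mathrm{Mod}_{g,n}$ and $\Gamma'\subseteq\mathrm{Mod}_{g',n'}$ have finite index. If $\phi:\overline M_\Gamma\to\overline M_{\Gamma'}$ is an isomorphism of varieties, then $(g,n)=(g',n')$ and $\phi$ is induced by a mapping class conjugating $\Gamma$ to $\Gamma'$. In particular*
$$\operatorname{Aut}(\overline M_\Gamma)\cong N(\Gamma)/\Gamma,$$
*where $N(\Gamma)$ is the normalizer of $\Gamma$ in $\mathrm{Mod}_{g,n}$.*

In genus zero the range is optimal.

**Theorem 2.** *For $n=5$ and $n=6$ there is a finite index subgroup $\Gamma\subset\mathrm{Mod}_{0,n}$ such that $\overline M_\Gamma$ has an automorphism not preserving the boundary.*

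Let $\overline H_{g,d}$ be the normalization of the space of admissible covers of genus $g$ and degree $d\geq2$ with $b=2g+2d-2$ ordered simple branch points. Let $\overline R_g$, $\overline S_g^\pm$ and $\overline M_g(\ell)$ be the compactified moduli spaces of Prym curves, of even and odd spin curves, and of curves with symplectic level $\ell$ structure.

**Theorem 3.** *If $b\geq8$, then $\operatorname{Aut}(\overline H_{g,d})\cong S_b$ and $\operatorname{Aut}(\overline H_{g,d}/S_b)$ is trivial. If $g\geq5$, then $\overline R_g$, $\overline S_g^+$ and $\overline S_g^-$ have no non-trivial automorphisms, and $\operatorname{Aut}(\overline M_g(\ell))\cong Sp(2g,\mathbb Z/\ell)$.*

The proof of Theorem 1 has three steps. In Section 2 we show that the boundary divisors which are covered by products can be recognized on the abstract variety. In Section 3 we recover from their conormal bundles the classes of certain curves which avoid the rest of the boundary. In Section 4 we use these curves to reduce to a computation in $\operatorname{Pic}(\overline M_{g,n})$. The use of the negativity of the normal bundle of the boundary goes back to S. Keel and J. McKernan [KM], as do our test curves in genus zero.

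We work over $\mathbb C$. Theorem 1 leaves out finitely many pairs with $1\leq g\leq4$; see Conjecture 4.3.

## 1. Finite covers of $\overline M_{g,n}$ and their strata

We will use the following known facts.

- **(F1)** Each class $\psi_i$ on $\overline M_{g,n}$ is nef and big, and has positive degree on every curve meeting $M_{g,n}$ [Ke, Theorem 0.4].
- **(F2)** The conormal bundle of the boundary branch corresponding to a node has class $\psi^++\psi^-$, the sum of the cotangent classes at the two sides of the node [ACG, Chapter XIII].
- **(F3)** A smooth curve, complete or not, has only finitely many non-constant morphisms to the stack $\mathcal M_{g,n}$, up to isomorphism [Ar], [IS].
- **(F4)** If $N\geq4$, a biholomorphism $T_{g,n}\to T_{g',n'}$ exists only when $(g,n)=(g',n')$, and is then induced by a mapping class [Ro], [EK].

Until Section 4.2 the pair $(g,n)$ is large. Thus $N\geq4$, and $N\geq7$ if $g\geq1$.

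**Lemma 1.1.** *The fixed locus in $T_{g,n}$ of a non-trivial mapping class has codimension at least two.*

*Proof.* We may assume that the mapping class is an automorphism of prime order $p$. Suppose that the quotient curve has genus $h$, with $r$ branch points and $c$ free orbits of marked points. The fixed locus has dimension $D=3h-3+r+c$. The Riemann–Hurwitz formula gives
$$N\geq pD+\tfrac{p-3}{2}\,r.$$
Assume $D\geq N-1$. If $p\geq3$ we get $N\leq1$. If $p=2$, then $r\leq D+3$ gives $N\leq6$, so $g=0$. But then $r=2$, and $N\leq3$. ∎

### 1.1. The canonical stack

Set $X=\overline M_\Gamma$, and let $f:X\to\overline M_{g,n}/S_n$ be the finite morphism. Choose $m$ such that $\Gamma$ contains the $m$-th power of every Dehn twist. Let $\mathcal R$ be the smooth stack obtained from $[\overline{\mathcal M}_{g,n}/S_n]$ by extracting an $m$-th root of every local branch of the boundary [MO]. If $t_e$ is the smoothing parameter of a node $e$, then locally $t_e=s_e^m$.

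By the choice of $m$, the cover $[T_{g,n}/\Gamma]$ extends to a finite étale cover $\mathcal Y\to\mathcal R$ with coarse space $X$. Hence $X$ has quotient singularities. It is therefore $\mathbb Q$-factorial and has a *canonical stack* $\mathcal X$. This is the unique smooth Deligne–Mumford stack with coarse space $X$ and trivial stabilizers in codimension one [Vi], [FMN, Section 4.1]. There is a morphism $\mathcal Y\to\mathcal X$, and isomorphisms of varieties lift to their canonical stacks.

**Lemma 1.2.** *The interior of $\mathcal X$ is $[T_{g,n}/\Gamma]$. Its boundary $\partial$ is a normal crossing divisor whose local branches correspond to the nodes. A suitable equation $u_e$ of the branch $e$ satisfies $t_e=u_e^{r_e}$ on a chart of $\mathcal Y$, where $r_e\in\mathbb Q_{>0}$ depends only on the irreducible component containing the branch.*

*Proof.* The first claim follows from Lemma 1.1. Locally $\mathcal Y=[V/G]$, with $G$ finite and acting faithfully. We may choose coordinates so that $G$ permutes the $s_e$ up to scalars and preserves the span of the other coordinates. A chart of $\mathcal X$ is $V/G_0$, where $G_0$ is generated by the pseudo-reflections of $G$.

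By Lemma 1.1 the mirror of a pseudo-reflection is one of the hyperplanes $s_e=0$. Such an element rescales $s_e$ and fixes all the other coordinates. Hence $G_0=\prod\mu_{a_e}$, where $a_e$ is the order of the generic stabilizer along the branch. Take $u_e=s_e^{a_e}$ and $r_e=m/a_e$. ∎

### 1.2. Strata

A *stratum* of codimension $k$ is a connected component $\mathcal S$ of the stack of points of $\mathcal X$ endowed with $k$ distinct ordered branches of $\partial$. We allow $k=0$. A stratum is smooth and proper, and carries the conormal bundles $\nu_1,\dots,\nu_k$ of its branches. The remaining branches cut out its boundary, whose complement we denote by $\mathcal S^\circ$.

A stratum has a dual graph $\tau$. Its coarse space has a finite surjective morphism $f_{\mathcal S}$ to a finite quotient of
$$\overline M_\tau=\prod_v\overline M_{g_v,n_v},$$
so we can pull back the invariant classes of $\overline M_\tau$. The *dimension* of a vertex $v$ is $3g_v-3+n_v$. By (F2) and Lemma 1.2,
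$$r_e\nu_e=f_{\mathcal S}^*(\psi_e^++\psi_e^-).\tag{1.1}$$
Likewise, the sum of the boundary divisors of $\overline M_\tau$ of a given type pulls back to
$$\sum_\Sigma r_\Sigma[\Sigma].\tag{1.2}$$
Here $\Sigma$ runs over the strata of that type obtained by adding a branch to $\mathcal S$, and $r_\Sigma$ is the number attached to the new branch. Classes supported on these divisors pull back by the same rule.

**Lemma 1.3.** *For every non-empty set $E$ of edges, the line bundles $\nu_e$ determine the total dimension of the vertices whose set of incident edges is exactly $E$.*

*Proof.* By (F1) and (1.1), the numerical dimension of $\sum_{e\in E}\nu_e$ is the total dimension of the vertices incident to some edge of $E$. Apply inclusion–exclusion. ∎

**Definition 1.4.** A component of $\partial$ is *split* if its dual graph has two vertices, both of positive dimension. A stratum is *split* if all of its branches belong to split components.

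The non-split components are those lying over the divisor $\delta_0$ of irreducible nodal curves and over the divisors $\delta_{0,\{i,j\}}$. The dual graph of a split stratum is a tree.

## 2. Morphisms from products

We will often use that a connected finite étale cover of a product is dominated by a product of finite étale covers.

**Lemma 2.1.** *Every split component is the image of a morphism $h:A\times B\to\mathcal X$ with the following properties:*

- *$A$ and $B$ are smooth and projective, with $\dim A\geq2$ and $\dim B\geq1$;*
- *$h$ is quasi-finite on a product of dense open subsets.*

*Proof.* Let the component lie over the image of $\overline{\mathcal M}_{g_1,n_1}\times\overline{\mathcal M}_{g_2,n_2}$. Take alterations of the two factors, followed by Kawamata and Bloch–Gieseker covers [La, Section 4.1.B]. This gives smooth projective varieties $A$ and $B$, generically finite over the factors, on which every boundary branch pulls back to $m$ times a divisor and the cotangent line at the node has an $m$-th root.

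By (F2) the gluing morphism lifts to $A\times B\to\mathcal R$. The pull-back of $\mathcal Y$ is finite étale over $A\times B$, and one of its components maps onto the given divisor. Dominate that component by a product of étale covers. Finally, both factors have positive dimension and $\dim A+\dim B=N-1\geq3$. ∎

**Lemma 2.2.** *Let $C_1,C_2$ be smooth curves and let $C_1\times C_2\to\mathcal S^\circ$ be a morphism. After replacing $C_1,C_2$ by finite étale covers, it induces a morphism to each factor $\mathcal M_{g_v,n_v}$, and each of these has image of dimension at most one.*

*Proof.* Once generic stabilizers are removed, $\mathcal S^\circ$ is finite étale over the corresponding open stratum of $[\overline{\mathcal M}_{g,n}/S_n]$. So is a product of fine level covers of the $\mathcal M_{g_v,n_v}$. Pulling back the latter cover gives the first claim. The second follows from (F3), applied to the curves $C_1\times\{c\}$. ∎

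Now let $V$ be a connected complex manifold, and let $h:V\to\mathcal S$ be a holomorphic map whose image meets $\mathcal S^\circ$. Let $W$ be an irreducible component of the preimage of the boundary of $\mathcal S$, and assume that $W$ is projective. We call *new* the branches of this boundary which contain the image of a general point of $W$.

On a normal finite cover $W'\to W$, the map $h$ lifts to the stratum obtained by adding the new branches. Each point of $W'$ determines an analytic branch $\{z=0\}$ of $W$. The normal bundles of these branches form a line bundle $N_{W'}$ on $W'$.

**Lemma 2.3.** *Let $C\subset W'$ be an irreducible complete curve through a general point, with $N_{W'}\cdot C\geq0$. Then the moduli of every vertex incident to a new edge are constant along $C$.*

*Proof.* Let $e$ be a new edge. The order $a>0$ of vanishing of $h^*u_e$ along $\{z=0\}$ is constant on $W'$. The map $u_e\mapsto h^*u_e\bmod z^{a+1}$ is a non-zero homomorphism $\nu_e\to N_{W'}^{-a}$. Hence $\nu_e\cdot C\leq0$. By (1.1) and nefness, both $\psi_e^+$ and $\psi_e^-$ have degree zero on $C$. Since $C$ meets the open stratum, the claim follows from (F1). ∎

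**Proposition 2.4.** *Let $\mathcal S$ be either $\mathcal X$ or a non-split stratum of codimension one. If $h:A\times B\to\mathcal S$ has the two properties in Lemma 2.1, then its image does not meet $\mathcal S^\circ$.*

*Proof.* Suppose that it does. Cutting by general hyperplanes, we may assume that $A$ is a surface and $B$ is a curve.

Assume that a component $W$ of the preimage of the boundary dominates both $A$ and $B$. Let $C$ be a component of a general fiber of $W'\to B$. It is not contracted by $h$. If $b$ is a local coordinate on $B$, then $z\mapsto(\partial z/\partial b)\,db$ defines a homomorphism $N_{W'}^{-1}\to\Omega_B|_{W'}$. It is non-zero because $W\to A$ is generically étale. Hence $N_{W'}\cdot C\geq0$.

The graph of $\mathcal S$ has only one vertex of positive dimension. So, after degeneration, every vertex of positive dimension is incident to a new edge. By Lemma 2.3 the curve $C$ is contracted, a contradiction.

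Therefore $h^{-1}(\mathcal S^\circ)$ is a product of open subsets. Restricting to a general product of curves, we get a generically finite morphism to $\mathcal S^\circ$. This contradicts Lemma 2.2. ∎

**Corollary 2.5.** *An isomorphism as in Theorem 1 induces a bijection between the split components.*

*Proof.* Lift the isomorphism to the canonical stacks and compose it with the morphism of Lemma 2.1. By Proposition 2.4 the image is a boundary component. The morphism lifts to the normalization of this component, which is a stratum. By Proposition 2.4 again, that stratum is split. The same argument applies to the inverse. ∎

## 3. Curves in the boundary

**Notation 3.1.** We identify $X=\overline M_\Gamma$ with $\overline M_{\Gamma'}$ through the isomorphism of Theorem 1. Thus $\mathcal X$ has two modular structures, and we mark the objects attached to the second one with a prime: $f'$, $\partial'$, $r'_e$. By Corollary 2.5 the two structures have the same split strata, with the same bundles $\nu_e$. We call a quantity *intrinsic* if it is the same for both structures.

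Let $E$ be the union of the components of $\partial'$ not contained in $\partial$. They are non-split. Let $Z\subset\overline M_{g,n}$ be the reduced preimage of $f(E)$. It is an $S_n$-invariant divisor containing no boundary divisor. Our aim is to prove that $Z=0$.

**Remark 3.2.** Let $\gamma$ be a general member of a covering family of curves on $\overline M_\tau$, where $\tau$ is the graph of a split stratum. If necessary we add to $\gamma$ its translates, so that it becomes invariant. Suppose that for every stratum $\mathcal S$ with graph $\tau$, the class $f_{\mathcal S}^*\gamma$ is proportional to that of a curve disjoint from the non-split components of $\partial'$. Then $Z\cdot\gamma=0$.

Indeed, $E$ contains no split stratum, and hence no component of the preimage of $\gamma$. Since $E\cdot f_{\mathcal S}^*\gamma=0$, the divisor $E$ is disjoint from that preimage. So $Z$ is disjoint from $\gamma$.

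### 3.1. Stars and bridges

A *tail* of type $(h,k)$ is a vertex of positive dimension and genus $h$, with $k$ legs and one edge.

- A *star* is a tree with a central vertex $\overline M_{0,4}$ attached to four tails, or to three tails and one leg. A *star curve* is obtained by varying the central vertex and fixing the tails.
- A *bridge* is a tree with a central vertex $\overline M_{1,2}$ attached to two tails. A *bridge curve* is a fiber of $\overline M_{1,2}\to\overline M_{1,1}$, with the tails fixed.

In both cases $d_a$ denotes the dimension of the $a$-th tail and $y_a$ its cotangent class at the node. We write $x_a$ for the conormal class of that node on $\overline M_\tau$, so that $x_a$ pulls back to $r_a\nu_a$.

**Lemma 3.3.** *On a star stratum the ratios $r_a/r_b$ are intrinsic. Moreover, $Z$ has degree zero on star curves.*

*Proof.* By Lemma 1.3, the graph for the second structure has a one-dimensional vertex incident to all the edges, and tails of dimensions $d_a$. So it is again a star.

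We have $x_a=p+y_a$, where $p$ is the class of a point of $\overline M_{0,4}$. Set $M=\prod x_a^{d_a}$. Then $\int x_bM$ is $d_b+1$ times a positive number independent of $b$. Hence the numbers
$$\frac{1}{d_b+1}\int_{\mathcal S}\nu_b\prod_a\nu_a^{d_a}$$
are proportional to the numbers $1/r_b$. This proves the first claim.

Order the edges cyclically. Using $p^2=0$ and $y_a^{d_a+1}=0$, we find
$$\prod_a y_a^{d_a}=M-\sum_a\frac{d_a}{d_{a+1}+1}\cdot\frac{x_{a+1}}{x_a}\,M.$$
The left side is a positive multiple of the class of a star curve. The right side is a homogeneous polynomial in the $x_a$ which depends only on the $d_a$. So the pull-backs of the star curves for the two structures are proportional. A general star curve meets only split components, and Remark 3.2 applies. ∎

**Lemma 3.4.** *A bridge stratum is a bridge stratum for the second structure as well. Moreover, $Z$ has degree zero on bridge curves.*

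*Proof.* By Lemma 1.3, the second graph has two tails of dimensions $d_1,d_2$ and a central vertex of dimension two. This vertex is $\overline M_{1,2}$ or $\overline M_{0,5}$. Let $\psi_1,\psi_2$ be the cotangent classes of the central vertex at the nodes. For either structure, and for $j=0,1,2$,
$$\int_{\mathcal S}\nu_1^{d_1+j}\nu_2^{d_2+2-j}=K\binom{d_1+j}{j}\binom{d_2+2-j}{2-j}\Big(\frac{r_2}{r_1}\Big)^j\int\psi_1^j\psi_2^{2-j},$$
with $K>0$ independent of $j$. Hence $\int\psi_1^2\int\psi_2^2\big/(\int\psi_1\psi_2)^2$ is intrinsic. It equals $1$ on $\overline M_{1,2}$ and $1/4$ on $\overline M_{0,5}$. This proves the first claim, and shows that $r_1/r_2$ is intrinsic.

Let $\delta$ be the divisor where the two points of $\overline M_{1,2}$ collide. Among the split strata obtained by adding a branch to $\mathcal S$, those over $\delta$ are the ones on which $\nu_1,\nu_2$ have numerical dimensions $d_1,d_2$. So they are the same for both structures.

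Let $\Sigma$ be one of them. Since $d_1+d_2=N-4\geq3$, we may assume $d_2\geq2$. The second tail then degenerates to a trivalent rational vertex carrying two tails, or a tail and a leg. Take a point of $\Sigma$ of this kind and smooth the second node. We obtain a star whose edges include the first and third branches of $\Sigma$. By Lemma 3.3 the ratio $r_\Sigma/r_1$ is intrinsic.

On $\overline M_{1,2}$ we have $\psi_1=\psi_2=\lambda+\delta$. Call this class $\psi$, so that $x_a=\psi+y_a$ and $\psi\cdot\delta=0$. The monomials $x_1^{d_1-1}x_2^{d_2+2}$ and $x_1^{d_1+2}x_2^{d_2-1}$ are positive multiples of
$$\psi^2y_1^{d_1-1}y_2^{d_2}\quad\text{and}\quad\psi^2y_1^{d_1}y_2^{d_2-1}.$$
Modulo these two classes, $x_1^{d_1+1}x_2^{d_2}$ equals $(d_1+1)\psi y_1^{d_1}y_2^{d_2}$. Hence $\psi y_1^{d_1}y_2^{d_2}=Q(x_1,x_2)$ for a homogeneous polynomial $Q$ depending only on $d_1,d_2$. A bridge curve is thus proportional to
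$$\lambda y_1^{d_1}y_2^{d_2}=Q(x_1,x_2)-\delta\,x_1^{d_1}x_2^{d_2}.$$
By (1.1) and (1.2), the pull-backs of this class for the two structures are proportional. A general bridge curve meets only split components, and Remark 3.2 applies. ∎

Bridges exist for every large pair with $g\geq1$. By symmetry, Lemma 3.4 shows that $g=0$ if and only if $g'=0$.

### 3.2. Genus zero

On a boundary divisor with a side of genus $h$ carrying $k$ legs, let $C_{h,k}$ be the curve obtained by moving the node along that side, everything else being fixed and general.

**Lemma 3.5.** *If $g=0$, then $Z\cdot C_{0,k}=0$ for $4\leq k\leq n-3$.*

*Proof.* Here $g'=0$ and $n'=n$. The graph of a split stratum of codimension two is a chain whose vertices carry $(a,b,c)$ legs, where $a,c\geq3$ and the first edge cuts off $a$ legs. By Lemma 1.3 this triple is intrinsic. Every split divisor contains such a stratum, so its type $\{a,n-a\}$ is intrinsic too.

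Let $|I|=k$, and set $d=k-2$ and $e=n-k-2$. Then $\delta_I=\overline M_{0,k+1}\times\overline M_{0,n-k+1}$ has factors of dimensions $d$ and $e$. The cotangent classes at the node define birational morphisms of the factors onto $\mathbb P^d$ and $\mathbb P^e$ [Ka]. Let $L,L'$ be the classes of general lines in these two spaces.

For $j\in I$, the divisor $\Sigma_j=\delta_I\cap\delta_{I\setminus\{j\}}$ comes from the exceptional divisor over one of $k$ points of $\mathbb P^d$. Let $L_j$ be a general line in that exceptional divisor. The curve $C_{0,k}$ is the strict transform of a rational normal curve through the $k$ points [Ka]. Hence $C_{0,k}\equiv dL-\sum_jL_j$.

Let $x$ and $y$ be the conormal classes of $\delta_I$ and $\delta_{I\setminus\{j\}}$. Then
$$x^{d+e}=\tbinom{d+e}{d},\qquad x^{d+e-1}\equiv\tbinom{d+e-1}{e}L+\tbinom{d+e-1}{d}L',$$
$$[\Sigma_j]x^ey^{d-1}=1,\qquad[\Sigma_j]x^ey^{d-2}\equiv L_j,\qquad[\Sigma_j]x^{e-1}y^{d-1}\equiv L'.$$

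If $2k\neq n$, set $\epsilon=1$ and $\gamma=C_{0,k}$. If $2k=n$, set $\epsilon=2$ and let $\gamma$ be the sum of the curves $C_{0,k}$ on the two sides.

Let $\mathcal S$ be a stratum over $\delta_I$, with number $r$. Let $\Sigma$ run over the strata of type $(n-k,1,k-1)$ obtained by adding a branch to $\mathcal S$, and put $\rho_\Sigma=r_\Sigma/r$. Pulling back the relations above gives
$$\sum_\Sigma\rho_\Sigma^d\int_\Sigma\nu_1^e\nu_2^{d-1}=\epsilon k\tbinom{d+e}{d}^{-1}\int_{\mathcal S}\nu_1^{d+e},\tag{3.1}$$
$$\frac{f_{\mathcal S}^*\gamma}{r^{d+e-1}}\equiv\epsilon d\tbinom{d+e-1}{e}^{-1}\nu_1^{d+e-1}-\sum_\Sigma[\Sigma]\Big(\rho_\Sigma^{d-1}\nu_1^e\nu_2^{d-2}+\frac ek\,\rho_\Sigma^d\,\nu_1^{e-1}\nu_2^{d-1}\Big).\tag{3.2}$$
Both formulas hold for the second structure too, with $\rho'_\Sigma$ in place of $\rho_\Sigma$.

Join two split components when they contain the two branches of a split stratum of type $(a,1,c)$. This relation is symmetric, so it defines a finite graph. In a connected component of this graph, choose a vertex where $\theta=r'/r$ is maximal. At that vertex $\rho'_\Sigma\leq\rho_\Sigma$ for all $\Sigma$. The integrals in (3.1) are positive and intrinsic, so equality holds for all $\Sigma$.

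Thus all the neighbors of the vertex also maximize $\theta$, and $\theta$ is constant on each connected component. Hence $\rho'_\Sigma=\rho_\Sigma$ everywhere. By (3.2) the two pull-backs of $\gamma$ are proportional.

The curve $C_{0,k}$ meets only $\delta_I$ and the $\delta_{I\setminus\{j\}}$, and these are split. We conclude by Remark 3.2. ∎

## 4. On the automorphisms of $\overline M_\Gamma$

### 4.1. The boundary is preserved

By [AC] we may write
$$Z\equiv a\lambda-b\delta_0+c_{0,1}\sum_i\psi_i-\sum c_{h,k}\delta_{h,k},\qquad c_{h,k}=c_{g-h,n-k}.$$
Here $\delta_{h,k}$ is the sum of the boundary divisors having a side of genus $h$ with $k$ legs, and each boundary divisor occurs once. For $g\leq1$ we may take $c_{0,1}=0$. For $g=0$ the first two terms are absent.

By (F2), we have
$$Z\cdot C_{h,k}=(2h-2+k)c_{h,k}+kc_{0,1}-kc_{h,k-1}.\tag{4.1}$$
Consider a star with parts of types $u_1,\dots,u_4$, where a leg has type $(0,1)$, and a bridge with tails of types $u,v$. Lemmas 3.3 and 3.4 say that
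$$\sum_{i=1}^4c_{u_i}=c_{u_1+u_2}+c_{u_1+u_3}+c_{u_2+u_3},\qquad c_u+c_v=c_{1,0}.\tag{4.2}$$

**Proposition 4.1.** *If $g=0$, then $Z=0$. If $g=1$, the class of $Z$ is a multiple of $\lambda$. If $g\geq2$, it is pulled back from $\overline M_g$, and for $g\geq3$ it equals $a\lambda-b\delta_0$.*

*Proof.* We first prove the statement modulo $\delta_{0,2}$. For $g\leq1$ write $c_k=c_{0,k}$.

*The case $g=0$.* By Lemma 3.5 and (4.1), the ratio $c_k/\binom k2$ is constant for $3\leq k\leq n-3$. Since $c_3=c_{n-3}$ and $n-3>3$, the constant is zero.

*The case $g=1$.* Set $D_j=c_{j+1}-c_j$. The stars with rational parts of sizes $i,j,1$ give $D_{i+j}=D_i+D_j$ for $i,j\geq3$ and $i+j\leq n-1$. Since $n\geq10$, we have $D_3+D_5=2D_4$ and $D_4+D_5=3D_3$.

It follows that $D_j=tj$ for $3\leq j\leq n-1$, with $t$ constant. Hence $c_j=t\binom j2+s$ for $3\leq j\leq n$. The star with rational parts of sizes $3,3,3$ gives $s=0$. The bridge with tails $(0,3)$ and $(0,n-3)$ gives $t=0$. Finally, $\delta_0=12\lambda$.

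*The case $g\geq2$.* Let $\delta_{h,k}$ be split with $h\geq2$. Degenerate the side of genus $h$ to a chain of rational curves, possibly empty, carrying $h$ elliptic tails and $k$ legs. We choose the chain trivalent and with an elliptic tail at each end. Then $C_{h,k}$ degenerates to a union of star curves and bridge curves, so $Z\cdot C_{h,k}=0$. For $k=0$ this gives $c_{h,0}=0$.

For $k\geq1$, let both the node and the $i$-th marked point move on a general curve $C$ of genus $h$. We get a blow-up of $C\times C$. The restriction of $Z$ to it is effective and has degree zero on the fibers $C_{h,k}$, so it is supported on fibers. Hence the diagonal has coefficient zero in the class of its image in $C\times C$.

The only classes contributing to this coefficient are $\psi_i$, the cotangent class at the node, and the divisor where the two moving points collide. Thus
$$c_{h,k}+c_{0,1}-c_{h,k-1}=0.$$
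Together with (4.1), this yields $c_{h,k}=0$. If $n\geq1$, the case $(h,k)=(2,1)$ then gives $c_{0,1}=0$.

For $g\geq3$ every split divisor has a side of genus at least two, so all split coefficients vanish. For $g=2$, the bridges with tails $(0,j)$ and $(1,n-j)$ give $c_{1,k}=c_{1,0}$ for $k\leq n-3$. As $c_{1,k}=c_{1,n-k}$ and $n\geq5$, all the $c_{1,k}$ are equal. The corresponding terms are therefore pulled back from $\overline M_2$.

*The coefficient $c_{0,2}$.* Let $n\geq2$. A general fiber of $\overline M_{g,n}\to\overline M_{g,n-1}$ is not contained in $Z$, and neither is a general curve $C_{g,n-2}$. By the above, $Z$ has degrees $-(n-1)c_{0,2}$ and $(2g+n-4)c_{0,2}$ on these curves. Both degrees are non-negative, so $c_{0,2}=0$. ∎

**Proposition 4.2.** *The divisor $Z$ is zero.*

*Proof.* Assume $Z\neq0$, so that $g\geq1$.

*The case $n\geq1$.* By Proposition 4.1, $Z$ has degree zero on the fibers of $\overline M_{g,n}\to\overline M_{g,n-1}$. Since $Z$ meets the interior, it contains a fiber over $M_{g,n-1}$. Choose a smooth family $\mathcal C\to\mathbb D$ of $(n-1)$-pointed curves over a disc, whose central fiber lies in $Z$ and whose other fibers avoid $Z$.

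The family is topologically trivial. Hence there is a finite cover $V\to\mathcal C$, branched only along the sections and smooth over $\mathbb D$, which lifts to $\mathcal Y$. We may choose the lift so that the central fiber $V_0$ maps into $E$.

Now consider $V\to\mathcal X$ for the second structure. Its image meets the interior, and $V_0$ is a component of the preimage of $\partial'$ with trivial normal bundle. By Lemma 2.3 the curve $V_0$ is contracted, which is absurd.

*The case $n=0$.* Here $g\geq5$ and $Z\equiv a\lambda-b\delta_0$. We have $a\neq0$, because $M_g$ has no non-constant regular functions.

Fix a general curve $C_1$ of genus two. Since $\lambda$ is not torsion on $M_{g-2,1}$, the divisor $Z$ meets a surface $C_1\times C_2\subset\delta_2$ with $C_2$ smooth of genus $g-2$. The class of $Z$ is trivial on this surface, so $Z$ contains it. Choose a deformation $\mathcal C\to\mathbb D$ of $C_2$ such that the other fibers of $C_1\times\mathcal C\to\mathbb D$ avoid $Z$.

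As in Lemma 2.1, after replacing $C_1$ and $\mathcal C$ by étale covers, $V=C_1\times\mathcal C$ lifts to a split stratum $\mathcal S$ of codimension one. We may assume that $V_0$ maps into $E$.

For the second structure, let $\kappa',\kappa''$ be the pull-backs of the ample classes $\kappa_1$ from the two factors of $\mathcal S$. Their product is a well-defined class on $\mathcal S$. For $t\neq0$, the surface $V_t$ maps finitely into the open stratum of the second structure. By Lemma 2.2 its image in each factor is then a curve, so $\kappa'\kappa''\cdot V_t>0$.

On the other hand, $V_0$ maps to the boundary and has trivial normal bundle. By Lemma 2.3 it projects to a point in any factor which acquires a new node. So $\kappa'\kappa''\cdot V_0=0$, a contradiction. ∎

*Proof of Theorem 1.* By Proposition 4.2 and symmetry, $\partial=\partial'$. By Lemma 1.2, $\phi$ restricts to an isomorphism $[T_{g,n}/\Gamma]\to[T_{g',n'}/\Gamma']$. It lifts to the universal covers, and (F4) shows that the lift is a mapping class conjugating $\Gamma$ to $\Gamma'$.

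Conversely, such a mapping class gives an isomorphism over $M_{g,n}/S_n$, which extends to the normalizations. Since $\mathrm{Mod}_{g,n}$ acts faithfully, an element of $N(\Gamma)$ induces the identity exactly when it lies in $\Gamma$. ∎

### 4.2. Five and six points on the line

*Proof of Theorem 2.* The Deligne–Mostow weights $(\frac25,\dots,\frac25)$ for $n=5$ and $(\frac13,\dots,\frac13)$ for $n=6$ define arithmetic lattices $\Lambda\subset PU(n-3,1)$. The lattice acts freely on the complement of a non-empty hyperplane arrangement $\mathcal H$ in the ball $\mathbb B$, and the quotient of this complement is $M_{0,n}$ [DM]. For $n=5$ we have $\mathbb B/\Lambda=\overline M_{0,5}$. For $n=6$ the toroidal compactification of $\mathbb B/\Lambda$ is $\overline M_{0,6}$ [GKS].

By arithmeticity, the geodesic symmetries at a dense set of points of $\mathbb B$ commensurate $\Lambda$. If they all preserved the closed set $\mathcal H$, then so would every geodesic symmetry. This is impossible, because any two points of $\mathbb B$ are exchanged by such a symmetry.

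Choose a symmetry $\iota$ commensurating $\Lambda$ with $\iota(\mathcal H)\neq\mathcal H$, and set $\Lambda_1=\Lambda\cap\iota\Lambda\iota$. The toroidal compactification of $\mathbb B/\Lambda_1$ is normal, finite over $\overline M_{0,n}$ and étale over $M_{0,n}$. So it has the form $\overline M_\Gamma$. Toroidal compactifications of ball quotients involve no choices, so $\iota$ induces an automorphism of $\overline M_\Gamma$. It does not preserve the boundary. ∎

### 4.3. Hurwitz spaces, Prym curves and spin curves

*Proof of Theorem 3.* The level $\ell$ subgroup is normal, with quotient $Sp(2g,\mathbb Z/\ell)$. The stabilizer in $Sp(2g,\mathbb F_2)$ of a non-zero vector fixes no other non-zero vector. The stabilizer of a quadratic refinement of the symplectic form fixes no other refinement. So the subgroups defining $\overline R_g$ and $\overline S_g^\pm$ are their own normalizers, and Theorem 1 gives the second statement.

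We turn to Hurwitz spaces. The case $d=2$ is immediate, so let $d\geq3$. By the theorem of Clebsch and Hurwitz, $\mathrm{Mod}_{0,b}$ acts transitively on the conjugacy classes of monodromy representations of connected simple covers [Fu]. Let $\rho$ be the class whose values on a geometric basis of loops are
$$\underbrace{(12),\dots,(12)}_{2g+2},\ (13),(13),\ \dots,\ (1d),(1d).$$
A *block* is a maximal run of equal entries. Let $\Gamma$ be the stabilizer of $\rho$, and let $\Gamma_1$ be its pure subgroup.

The cube of the half twist along the standard arc joining two points in different blocks fixes $\rho$. Hence $\Gamma/\Gamma_1\cong S_b$. It follows that $\overline H_{g,d}=\overline M_{\Gamma_1}$ and $\overline H_{g,d}/S_b=\overline M_\Gamma$.

Since $\Gamma\subseteq N(\Gamma)\subseteq N(\Gamma_1)$, by Theorem 1 it suffices to show that $N(\Gamma_1)=\Gamma$. So let $\rho'=(t_1,\dots,t_b)$ be a class with pure stabilizer $\Gamma_1$. We must prove that $\rho'=\rho$.

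Consider a simple closed curve with monodromy $z$, and let $G_{\rm in},G_{\rm out}$ be the monodromy groups of its two sides. Its Dehn twist fixes the conjugacy class of the representation if and only if there is an element $c$ centralizing $G_{\rm out}$ such that $c^{-1}z$ centralizes $G_{\rm in}$.

For a curve enclosing two points, this happens exactly when the two transpositions commute. Indeed, if they do not commute, then $z\in G_{\rm out}$ is a $3$-cycle on their support. So $G_{\rm out}$ is transitive and generated by transpositions, hence equal to $S_d$. This forces $c=1$, while $z$ does not centralize $G_{\rm in}$.

Therefore $t_i$ and $t_j$ commute exactly when $i$ and $j$ lie in the same block. If $t_i$ is constant on each block, we have $d-1$ pairwise overlapping transpositions generating $S_d$. They share a letter, and so $\rho'=\rho$.

Otherwise some block contains two disjoint transpositions. The commutation relations force all the $t_i$ to be supported on their four letters, so $d=4$. The three blocks map to the three transpositions of $S_3=S_4/V_4$. The product of two entries in a block lies in a subgroup of order two of $V_4$, and these three subgroups are distinct.

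Take a curve enclosing two consecutive points $i,i+1$ of the first block and the two points $j,j+1$ of another block. Its monodromy under $\rho$ is trivial, so its Dehn twist fixes $\rho$, and hence also $\rho'$.

The first block has at least four points, since $b\geq8$. So for $\rho'$ both $G_{\rm in}$ and $G_{\rm out}$ surject onto $S_3$, and thus have trivial centralizers in $S_4$. Hence $t_it_{i+1}t_jt_{j+1}=1$, which gives $t_i=t_{i+1}$ and $t_j=t_{j+1}$. So the entries are constant on each block after all. ∎

### 4.4. A conjecture on the remaining cases

The counterexamples of Theorem 2 occur in dimension at most three, where Proposition 2.4 gives no information on divisors. We do not know any in higher dimension.

**Conjecture 4.3.** *If $3g-3+n\geq4$, then every automorphism of $\overline M_\Gamma$ preserves the boundary, for every finite index subgroup $\Gamma\subseteq\mathrm{Mod}_{g,n}$.*

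Theorem 1 proves this except for twelve pairs: $(1,n)$ with $4\leq n\leq9$, $(2,n)$ with $1\leq n\leq4$, $(3,0)$ and $(4,0)$.
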